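\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Conj}{\mathfrak{C}}
\newcommand{\cc}{^{\mathfrak c}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Change of Variables for the Entropic Measure]{A Change of Variable Formula for the Entropic Measure on Multidimensional Spaces}
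\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Girsanov type theorem for the entropic measure $\PP^\beta$ on closed manifolds and convex bodies of any dimension. By polar factorization, each diffeomorphism $h$ induces a transformation $\mu\mapsto h\star\mu$ of $\cP(M)$ which on the unit interval is the push forward. The entropic measure is quasi-invariant under it, with density
$$\exp\Big(\beta\int_M\log|\det Dh|\,d\mu\Big)\cdot Y^0_h(\mu).$$
Here $Y_h^0$ is an infinite determinant, given by weighted counts of spanning trees on the holes of $\mu$.

We also prove that the Wasserstein diffusion is non-degenerate on every closed manifold with a point of positive sectional curvature, and we confirm Sturm's conjecture that all closed manifolds are conjugation regular.
\end{abstract}

\maketitle

\section{Introduction}

The entropic measure is a probability measure on the Wasserstein space $\cP(M)$ which gives a meaning to the formal expression
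\begin{equation}\label{ansatz}
d\PP^\beta(\mu)=\frac1Z\exp\big(-\beta\cdot\Ent(\mu|m)\big)\,d\PP^0(\mu).
\end{equation}
It was introduced by von Renesse and Sturm \cite{RS} for 1-dimensional $M$. Their key result is its quasi-invariance under $\mu\mapsto h_*\mu$ for diffeomorphisms $h$. On the circle the density reads
\begin{equation}\label{oned}
\exp\Big(\beta\int\log h'\,d\mu\Big)\cdot\prod_{I\text{ gap of }\mu}\frac{\sqrt{h'(I_-)\,h'(I_+)}}{|h(I)|/|I|}.
\end{equation}
This formula leads to integration by parts and to the Wasserstein diffusion. It can also be read as a Girsanov theorem for the Gamma process \cite{RYZ}.

In \cite{St09}, Sturm defined $\PP^\beta$ in every dimension as the image of the Dirichlet-Ferguson process $\Q^\beta$ under the conjugation map $\Conj$. This map sends $\mu=g_*m$ to $\mu\cc=f_*m$, where $g$ is a monotone (i.e.\ optimal) map and $f$ is its generalized inverse. He asked for a multidimensional analogue of \eqref{oned}, and conjectured that its density is $\exp(\beta\int\log\det Dh\,d\mu)$ times an unspecified factor independent of $\beta$. In \cite{St24} he constructed a Wasserstein diffusion on every closed manifold by relaxation. With the help of isometries he showed that it is non-degenerate on spheres and tori. The case of other manifolds was left open.

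\medskip

Our starting point is that the 1-dimensional transformation has \emph{two} extensions. On $[0,1]$, the measure $h_*\mu$ is obtained by replacing $g$ with $h\circ g$ or, equivalently, $f$ with $f\circ h^{-1}$. In higher dimensions these compositions are no longer monotone, and their monotone rearrangements are no longer inverse to each other. The first choice gives the push forward. The second one gives
$$h\star\mu:=\Conj\big((f\circ h^{-1})_*m\big).$$
For this extension we prove a formula of the conjectured form, on all closed manifolds and all convex bodies:
\begin{equation}\label{main}
\int U(h\star\mu)\,\exp\Big(\beta\int_M\log|\det Dh|\,d\mu\Big)\,Y^0_h(\mu)\;d\PP^\beta(\mu)=\int U\,d\PP^\beta .
\end{equation}
We also identify the second factor. If $A_1,A_2,\ldots$ are the holes of $\mu$, that is, the sets on which $f$ is constant, in decreasing order of volume, then
\begin{equation}\label{Yh}
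Y^0_h(\mu)=\lim_{K\to\infty}\ \det\left(\frac{\partial\, m(h(A_i))}{\partial\, m(A_j)}\right)_{i,j=2}^K\cdot\prod_{i=1}^K\frac{m(A_i)}{m(h(A_i))},
\end{equation}
where $A_j$ is enlarged at the expense of $A_1$. See Theorem \ref{girsanov} and Corollary \ref{diffeo}. We make no assertion about the ordinary push forward in dimension $n\ge2$.

The transformation changes all the infinitely many weights of the Dirichlet-Ferguson process in a nonlinear way, and each new weight depends on all the old ones. Two facts make it tractable. Firstly, by the matrix-tree theorem the determinant in \eqref{Yh} is an average of products with one factor for each hole, and that factor lies between the extreme values of $|\det Dh|$ on the hole. Secondly, on every manifold the sum of the diameters of the holes has all exponential moments (Theorem \ref{small}). On the way we prove the conjecture of \cite{St24} that every closed manifold is conjugation regular (Theorem \ref{regular}).

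\medskip

The same tools apply to the Wasserstein Dirichlet form $\cE_W$ of \cite{St24}. We show that if $M$ has positive sectional curvature at a single point $x_*$, or is flat near $x_*$, then
$$\cE_W\Big(\mu\mapsto\int V\,d\mu\Big)>0\qquad\text{whenever }\Hess V(x_*)\neq0$$
(Theorem \ref{moves}). Thus the Wasserstein diffusion is non-degenerate on all positively curved manifolds, on all closed hypersurfaces of Euclidean space and on all closed surfaces of nonnegative Euler characteristic. No symmetry is required. The case of negatively curved manifolds remains open.

\section{Potentials and Their Stability}

In what follows, $M$ is a smooth closed connected Riemannian manifold of dimension $n$, or a convex body in $\R^n$. The measure $m$ is the normalized volume, $\cP=\cP(M)$ carries the weak topology, and $c=d^2/2$. The letter $\rho$ denotes a strictly positive H\"older continuous probability density with respect to $m$.

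Put $\psi\cc(x)=\sup_{y\in M}[-c(x,y)-\psi(y)]$. A function $\psi$ is a \emph{potential} if $\psi=\varphi\cc$ for $\varphi:=\psi\cc$. To a potential we attach the maps, measures and closed \emph{cells}
$$g=\exp(\nabla\psi),\quad f=\exp(\nabla\varphi),\quad\mu=g_*m,\quad\nu=f_*m,$$
$$A(y)=\{x\in M:\ \varphi(x)+\psi(y)+c(x,y)=0\}.$$
Thus $x\in A(y)$ if and only if $y$ minimizes $\psi+c(x,\cdot)$. By definition $\mu\cc=\Conj(\mu)=\nu$. The objects attached to a second potential $\psi'$ carry primes. We use the following standard facts, see \cite{Mc,Vi,St09}.
\begin{enumerate}
\item Potentials are uniformly Lipschitz. There are a constant $\Lambda$ and finitely many coordinate balls, whose halves cover $M$, in which all the functions $-c(\cdot,y)+\Lambda|\cdot|^2$ are convex. For a convex body one uses a single ball, to which potentials are extended by their defining suprema.
\item If $\psi$ is differentiable at an interior point $y$, then $A(y)=\{g(y)\}$. If $\varphi$ is differentiable at an interior point $x$, then $f(x)$ is the only $y$ with $x\in A(y)$. In particular, $\nu(\{y\})=m(A(y))$.
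\item The maps $\psi\mapsto g_*m$ and $\psi\mapsto f_*(\rho m)$ are homeomorphisms from the compact space of potentials modulo constants, with the uniform topology, onto $\cP$.
\end{enumerate}

Given two potentials, put $w=\psi'-\psi$. From the definitions, $\varphi-\varphi'\le w(y)$ on $A(y)$ and $\varphi-\varphi'\ge w(y)$ on $A'(y)$. Hence $\osc w=\osc(\varphi-\varphi')$ and
\begin{equation}\label{basic}
w\circ f'\ \le\ \varphi-\varphi'\ \le\ w\circ f\qquad\text{a.e.}
\end{equation}
At a.e.\ point $x$ where the second inequality is an equality we have $x\in A'(f(x))$, and therefore $\nabla\varphi(x)=\nabla\varphi'(x)$. This yields a comparison principle of the familiar type.

\begin{lemma}\label{comparison}
If $W=\{\psi'>\psi\}\neq M$ and $\nu'\ge\nu$ on $W$, then $W$ is empty.
\end{lemma}

\begin{proof}
We have $\int w^+d\nu'\ge\int w^+d\nu$. By \eqref{basic}, $w^+\circ f'=(\varphi-\varphi')^+=w^+\circ f$ a.e. Hence $\nabla\varphi=\nabla\varphi'$ a.e.\ on $\{\varphi>\varphi'\}$, and $(\varphi-\varphi')^+$ is constant. A positive constant would give $W=M$. Thus $\varphi\le\varphi'$, that is, $\psi'\le\psi$.
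\end{proof}

The next estimate is a variant of the strong convexity estimates for the Kantorovich functional in \cite{MDC,KLM}. We include a short proof.

\begin{proposition}\label{stability}
There is $C=C(M)$ such that for any two potentials
$$\Big(\int_M|\nabla\varphi-\nabla\varphi'|\,dm\Big)^2\le C\int_M w\,d(\nu-\nu').$$
In particular, $\osc w\le C\,\|\nu-\nu'\|_{TV}^{1/(2n+2)}$.
\end{proposition}

\begin{proof}
In a chart, $\Phi(t,x)=(\psi+tw)\cc(x)+\Lambda|x|^2$ is jointly convex, being a supremum of jointly convex functions. Its mollifications satisfy $|\nabla_x\partial_t\Phi_\varepsilon|^2\le\partial_t^2\Phi_\varepsilon\cdot\Delta_x\Phi_\varepsilon$. Let $B$ be the half ball (or the convex body itself). Then $\int_B\Delta_x\Phi_\varepsilon\,dx\le C$ by the Lipschitz bound. Integration over $[0,1]\times B$ and the Cauchy-Schwarz inequality give
$$\Big(\int_B|\nabla_x\Phi_\varepsilon(1,x)-\nabla_x\Phi_\varepsilon(0,x)|\,dx\Big)^2\le C\int_B\big[\partial_t\Phi_\varepsilon(1,x)-\partial_t\Phi_\varepsilon(0,x)\big]dx.$$
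For a.e.\ $x$ the suprema defining $\Phi(0,x)$ and $\Phi(1,x)$ are attained only at $f(x)$ and $f'(x)$. So $\Phi$ is differentiable at these points, with $\partial_t\Phi(0,x)=-w(f(x))$ and $\partial_t\Phi(1,x)=-w(f'(x))$. Let $\varepsilon\to0$. The integrand $w\circ f-w\circ f'$ is nonnegative by \eqref{basic}, so we may sum over the charts.

For the second claim, the Lipschitz bound and the $L^1$-Poincar\'e inequality give $\osc(\varphi-\varphi')^{n+1}\le C\int|\nabla\varphi-\nabla\varphi'|\,dm$, and $\osc w$ is bounded.
\end{proof}

\section{The Holes of the Entropic Measure}

We begin with the conjecture of \cite{St24}, which was proved there for spheres and tori and in \cite{St09} for convex bodies.

\begin{theorem}\label{regular}
Every closed manifold is conjugation regular. That is, for every $\nu\in\cP$ and $z\in M$ there is an open set $O$ with $m(O)=\nu(\{z\})$, $f\equiv z$ on $O$ and $\nu\cc(O)=0$.
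\end{theorem}

\begin{proof}
Let $O$ be the interior of $A(z)$ with the cut locus of $z$ removed. On $O$ the function $\varphi=-c(\cdot,z)-\psi(z)$ is smooth. Hence $f\equiv z$ there, and $O$ is disjoint from $A(y)$ for $y\neq z$. Thus $\nu\cc(O)=m(g\in O)=0$.

It remains to prove $m(\partial A(z))=0$. Let $x\in\partial A(z)$ be a point of differentiability of $\varphi$ outside the cut locus of $z$. Choose $x_k\to x$ with $x_k\notin A(z)$, and $y_k$ with $x_k\in A(y_k)$. Then $y_k\ne z$ and $y_k\to z$. The function
$$u_k=c(\cdot,z)+\psi(z)-c(\cdot,y_k)-\psi(y_k)$$
is positive at $x_k$ and nonpositive on $A(z)$. Near $(x,z)$ the cost is smooth with invertible mixed Hessian. So in a fixed chart around $x$ we have $|\nabla u_k(x_k)|\ge d(y_k,z)/C$ and $|D^2u_k|\le C\,d(y_k,z)$. Therefore $\{u_k>0\}$ contains a ball of fixed radius with $x_k$ on its boundary. In the limit we obtain an open ball, disjoint from $A(z)$, with $x$ on its boundary. Hence $x$ is not a density point of $A(z)$, and Lebesgue's density theorem finishes the proof.
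\end{proof}

\begin{corollary}
On every closed manifold, $\PP^\beta$-a.e.\ $\mu$ has no atoms and its topological support is an $m$-zero set.
\end{corollary}

\begin{proof}
The measure $\nu=\mu\cc$ is a.s.\ discrete with full support. The open sets attached to its atoms have total volume $1$ and are not charged by $\mu$. An atom of $\mu$ would give a nonempty open set not charged by $\nu$.
\end{proof}

We need quantitative information on the holes, both for $\Q^\beta$ and for its finite approximations. Let $z_1,z_2,\ldots$ be iid with law $m$. For $N\in\{2,3,\ldots,\infty\}$ let $t_k^N$, $k\le N$, be independent of each other and of the $z_i$, with laws $\mathrm{Beta}(1+\beta/N,\,\beta-k\beta/N)$ for $k<N$ and with $t_N^N=1$. Put
$$r_k^N=\prod_{i<k}(1-t^N_i),\qquad\lambda_k^N=t_k^Nr_k^N,\qquad\nu_N=\sum_{k\le N}\lambda^N_k\delta_{z_k}.$$
Then $\nu_\infty$ has law $\Q^\beta$. For finite $N$ the weights are a size-biased permutation of a symmetric Dirichlet vector with parameter $\beta/N$, see \cite[Section 3.2]{Pi}. We couple the different $N$ through quantiles. Then $t_k^N\to t_k^\infty$, so $\nu_N\to\nu_\infty$ a.s. The likelihood ratio of the two Beta laws is monotone, so also $r_k^N\le r_k^\infty$.

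\begin{lemma}\label{omega}
For every potential $\psi$ and $\varepsilon>0$ there is a function $\omega:M\to[0,\diam M]$, jointly Borel in $(\psi,\varepsilon,y)$, such that $\int\omega\,dm\le C\sqrt\varepsilon$ and
$$\diam A'(y)\le\omega(y)\qquad\text{for all $y$ and all potentials $\psi'$ with }\osc(\psi'-\psi)\le\varepsilon.$$
\end{lemma}

\begin{proof}
We may assume that $r=\sqrt\varepsilon$ is small. In a chart, put $u=\psi+\Lambda|\cdot|^2$ and
$$S(y)=\sum_{k=1}^n\big[u(y+re_k)+u(y-re_k)-2u(y)\big].$$
Since $u$ is convex and Lipschitz, $S\ge0$ and $\int_BS\,dy\le Cr^2$. Each point of $A'(y)$ is $\exp_yp$ for some subgradient $p$ of $\psi'$ at $y$. The subdifferential of a convex function has diameter at most the sum of its second differences divided by $r$. Thus $\diam A'(y)\le C(S(y)+2n\varepsilon)/r$. Truncate this bound at $\diam M$.
\end{proof}

\begin{theorem}\label{small}
Let $\alpha\in(0,1]$ and $E^N_K=\sum_{K<k\le N}(\diam A(z_k))^\alpha$, where the cells are those of $\nu_N$. For every $p>0$,
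$$\sup_N\,\E\exp(pE^N_0)<\infty\qquad\text{and}\qquad\lim_{K\to\infty}\sup_N\,\E\exp(pE_K^N)=1.$$
\end{theorem}

\begin{proof}
Compare $\nu_N$ with $\sum_{i<k}\lambda_i^N\delta_{z_i}+r_k^N\delta_{\bar z}$ for a fixed point $\bar z$. By Proposition \ref{stability} and Lemma \ref{omega}, $\diam A(z_k)\le\omega_k(z_k)$, where the function $\omega_k$ depends only on the weights and on $z_1,\ldots,z_{k-1}$. With $\gamma=\alpha/(4n+4)$ we have
\begin{equation}\label{conditional}
\E\big[\omega_k(z_k)^\alpha\,\big|\,(\lambda_i^N)_i,\,z_1,\ldots,z_{k-1}\big]\le C\,(r^N_k)^\gamma .
\end{equation}
As $\omega_k$ is bounded, the conditional expectation of $\exp(p\,\omega_k(z_k)^\alpha)$ is at most $\exp(C_p(r_k^N)^\gamma)$. Successive conditioning gives
$$\E\exp(pE_K^N)\le\E\exp\Big(C_p\sum_{k>K}(r_k^\infty)^\gamma\Big).$$
The points $r_k^\infty$, $k\ge2$, form a Poisson process on $]0,1[$ with intensity $\beta\,dr/r$. So for $K=0$ the right hand side equals $\exp\big(C_p+\beta\int_0^1(e^{C_pr^\gamma}-1)\,dr/r\big)<\infty$. Dominated convergence gives the second claim.
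\end{proof}

\section{Moving Mass between Finitely Many Atoms}

Let $\nu=\sum_i\lambda_i\delta_{z_i}$ have finitely or infinitely many distinct atoms, and let $I$ be a finite set of at least two indices. Denote by $\Delta_I$ the open simplex of probability measures which agree with $\nu$ outside $\{z_i:i\in I\}$ and charge each of these points. It is parametrized by $\lambda=(\lambda_i)_{i\in I}$. On $\Delta_I$ we consider the cells $A_i=A(z_i)$, the \emph{heights} $a=(\psi(z_i))_{i\in I}$ modulo constants, and the new weights
$$\lambda_i^\rho=\int_{A_i}\rho\,dm .$$
For finitely many atoms, estimates like the following appear in \cite{BK}. We need them uniformly in the remaining atoms.

\begin{lemma}\label{chart}
Consider two measures in $\Delta_I$ whose weights at the $z_i$, $i\in I$, are at least $\ell$, and let $w=\psi'-\psi$.
\begin{enumerate}
\item The maximum and the minimum of $w$ are attained on $\{z_i:i\in I\}$.
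\item $C^{-1}|\lambda-\lambda'|\le\osc w\le C\ell^{-2}|\lambda-\lambda'|$, where $C$ depends only on $M$, $|I|$ and a lower bound for the mutual distances of the $z_i$, $i\in I$.
\item If $a'$ arises from $a$ by lowering $a_j$, then $A_j\subset A_j'$ and $A_i'\subset A_i$ for $i\in I\setminus\{j\}$.
\item The map $\lambda\mapsto a$ is injective and locally bi-Lipschitz with open image. The functions $\lambda_i^\rho$, $i\in I$, are locally Lipschitz on $\Delta_I$. The constants do not depend on the other atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{comparison} to $\psi$ and $\psi'-\max_{i\in I}w(z_i)$. Then exchange the two potentials.

(ii) Put $G=\int|\nabla\varphi-\nabla\varphi'|\,dm$. Proposition \ref{stability} gives $G^2\le C\osc w\cdot|\lambda-\lambda'|$. On the one hand,
$$|\lambda-\lambda'|\le C\,W_1(\nu,\nu')\le C\int d(f,f')\,dm\le CG .$$
On the other hand, by (i) we have $\varphi-\varphi'\ge\max w$ on some $A_i'$ and $\varphi-\varphi'\le\min w$ on some $A_j$, with $i,j\in I$. Both cells have volume at least $\ell$, so $\ell\osc w\le CG$ by the Poincar\'e inequality. Combining these bounds gives both claims.

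(iii) By (i), $w$ is minimal at $z_j$ and maximal at the other $z_i$. Recall that $x\in A(y)$ means that $y$ minimizes $\psi+c(x,\cdot)$.

(iv) The first claim follows from (i), (ii) and invariance of domain. In the situation of (iii), $|\lambda_i^\rho-\lambda_i'^\rho|\le\max\rho\cdot|\lambda_i-\lambda_i'|$. So $\lambda_i^\rho$ is Lipschitz in each of the coordinates $a_j$.
\end{proof}

Let $o\in I$, the \emph{root}, and let $\partial/\partial\lambda_j$ be the derivative in the direction $\delta_{z_j}-\delta_{z_o}$. At a.e.\ point of $\Delta_I$, both $a$ and $(\lambda^\rho_i)_{i\in I}$ are differentiable. At such a point we define, for $o\in S\subset I$,
\begin{equation}\label{YS}
J_S=\det\Big(\frac{\partial\lambda_i^\rho}{\partial\lambda_j}\Big)_{i,j\in S\setminus\{o\}},\qquad Y_S=J_S\cdot\prod_{i\in S}\frac{\lambda_i}{\lambda_i^\rho}.
\end{equation}
These numbers do not depend on $I$. The key estimate is the following.

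\begin{proposition}\label{tree}
For $o\in S\subset I$ we have $J_S>0$ and
$$\prod_{i\in I\setminus S}\min_{A_i}\rho\ \le\ \frac{J_I}{J_S}\ \le\ \prod_{i\in I\setminus S}\max_{A_i}\rho .$$
Consequently, $|\log Y_I-\log Y_S|\le\sum_{i\in I\setminus S}\osc_{A_i}\log\rho$.
\end{proposition}

\begin{proof}
Put $L_{ij}=\partial\lambda_i/\partial a_j$ and $L^\rho_{ij}=\partial\lambda_i^\rho/\partial a_j$ for $i,j\in I$. Both matrices have vanishing row sums. Lowering $a_j$ removes a subset of $A_i$ for $i\ne j$, by Lemma \ref{chart}(iii). Hence $L_{ij}\ge0$ and
\begin{equation}\label{entries}
\min_{A_i}\rho\cdot L_{ij}\le L^\rho_{ij}\le\max_{A_i}\rho\cdot L_{ij}\qquad(i\neq j).
\end{equation}
Let $L^S$ have the rows of $L^\rho$ for $i\in S$ and those of $L$ for $i\notin S$. A hat will indicate deletion of the row and the column $o$. The matrix $\hat L$ is invertible by Lemma \ref{chart}(iv). The rows of $\hat L^S\hat L^{-1}$ are $(\partial\lambda_i^\rho/\partial\lambda_j)_j$ for $i\in S$ and unit vectors for $i\notin S$. Therefore $J_S=\det\hat L^S/\det\hat L$. By the matrix-tree theorem for directed graphs \cite{Tu},
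\begin{equation}\label{kirchhoff}
J_S=\sum_T\prod_{i\neq o}L^S_{i,T(i)}\ \Big/\ \sum_T\prod_{i\ne o}L_{i,T(i)} .
\end{equation}
The sums run over the spanning trees on $I$ directed towards $o$, and $T(i)$ is the successor of $i$. All terms are nonnegative and contain exactly one entry from each row $i\neq o$. So the first claim follows from \eqref{entries}. For the second one, note that $\lambda_i^\rho/\lambda_i$ also lies between $\min_{A_i}\rho$ and $\max_{A_i}\rho$.
\end{proof}

\begin{example}
Let $M\subset\R^n$ have volume $1$, let $\nu$ have finitely many atoms, and let $I$ consist of all of them. Then
$$L_{ij}^\rho=\frac1{|z_i-z_j|}\int_{A_i\cap A_j}\rho\,d\mathcal H^{n-1}\qquad(i\neq j),$$
see \cite{KMT}. So \eqref{kirchhoff} is a ratio of weighted counts of spanning trees in the adjacency graph of the Laguerre tessellation. For $M=[0,1]$ and $\rho=h'$ this graph is a path, and there is only one tree. Then $Y_I$ is the product of the values of $h'$ at the break points, divided by $\prod_i|h(A_i)|/|A_i|$. This is the origin of the product in \eqref{oned}.
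\end{example}

\section{The Change of Variable Formula}

As pointed out in \cite[Remarks 3.2, 6.3]{St09}, the two transports in the conjugation map may start from different reference measures. We keep $\mu=g_*m$ and change the other one.

\begin{definition}
Let $\Theta_\rho$ be the homeomorphism $f_*m\mapsto f_*(\rho m)$ of $\cP$. The \emph{entropic measure relative to $\rho m$}, denoted by $\PP^\beta_\rho$, is the law of $\mu$ when $\Theta_\rho(\mu\cc)$ has law $\Q^\beta$.
\end{definition}

Thus $\PP_1^\beta=\PP^\beta$ and $\Theta_\rho(\sum\lambda_i\delta_{z_i})=\sum\lambda_i^\rho\delta_{z_i}$. Here is the heuristic picture. The measure $\Q^\beta$ has the formal density $\exp(-\beta\Ent(m|\cdot))$. If $f$ is a diffeomorphism, then $m=f_*\mu$, and so
$$\Ent\big(m\,\big|\,\Theta_\rho(\mu\cc)\big)=\Ent(\mu|\rho m)=\Ent(\mu|m)-\int\log\rho\,d\mu .$$
Hence \eqref{ansatz} predicts the density $\exp(\beta\int\log\rho\,d\mu)$, up to a Jacobian for $\PP^0$. We now prove this.

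\begin{theorem}\label{girsanov}
Let $M$ be a closed manifold or a convex body, $\beta>0$, and $\rho$ a positive H\"older continuous probability density. Write $\mu\cc=\sum_i\lambda_i\delta_{z_i}$ with $\lambda_1>\lambda_2>\ldots$, and take the root $o=1$. Then the limit
$$Y^0_\rho(\mu)=\lim_{K\to\infty}\ \det\Big(\frac{\partial\lambda_i^\rho}{\partial\lambda_j}\Big)_{i,j=2}^K\cdot\prod_{i=1}^K\frac{\lambda_i}{\lambda_i^\rho}$$
exists for $\PP^\beta$-a.e.\ $\mu$. Both $Y_\rho^0$ and $1/Y_\rho^0$ belong to $L^p(\PP^\beta)$ for all $p<\infty$. The measures $\PP_\rho^\beta$ and $\PP^\beta$ are equivalent, and
$$\frac{d\PP^\beta_\rho}{d\PP^\beta}(\mu)=\exp\Big(\beta\int_M\log\rho\,d\mu\Big)\cdot Y^0_\rho(\mu).$$
\end{theorem}

\begin{proof}
We use the measures $\nu_N$ and the labelling of Section 3, with $\alpha$ the H\"older exponent of $\rho$. For finite $K\le N$, let $Y_K^N$ be the quantity \eqref{YS} for $\nu_N$ and $S=\{1,\ldots,K\}$, rooted at the heaviest atom of $S$.

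\medskip
\emph{Step 1: Existence of the limit.} Condition on the points $z_i$ and on the weights with index $>K$. Then the first $K$ weights have a positive continuous density on their simplex. So by Lemma \ref{chart}(iv) all the determinants are a.s.\ defined. Proposition \ref{tree} with $S=\{o\}$ gives
\begin{equation}\label{dominated}
|\log Y_K^N|\le C(1+E_0^N).
\end{equation}
Since $E_0^\infty<\infty$ a.s., the same proposition shows that $Y_S$ has a limit $Y^0_\rho$ as $S$ exhausts the atoms of $\nu_\infty$, the root being the heaviest atom. The limit does not depend on the exhaustion and obeys the bound \eqref{dominated}. Theorem \ref{small} yields the integrability claims, and also $Y_K^\infty\to Y_\rho^0$ in $L^1$.

\medskip
\emph{Step 2: Finitely many atoms.} Let $N<\infty$ and fix the points $z_1,\ldots,z_N$. Then $\Theta_\rho$ is a locally Lipschitz bijection of the open simplex of all weights. Its Jacobian is the determinant in $Y_N^N$, for any choice of the root. The symmetric Dirichlet density is proportional to $\prod_i\lambda_i^{\beta/N-1}$. Thus for every $U\in C(\cP)$ the area formula gives
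\begin{equation}\label{finite}
\E\big[U(\Theta_\rho\nu_N)\,X_N\,Y_N^N\big]=\E\,U(\nu_N),\qquad X_N:=\prod_{i=1}^N\Big(\frac{\lambda_i^\rho}{\lambda_i}\Big)^{\beta/N}.
\end{equation}
This identity is not affected by the size-biased relabelling. The factor $X_N$ is bounded uniformly in $N$. As $Y^N_N$ does not depend on the root, Proposition \ref{tree} gives $|\log Y_N^N-\log Y_K^N|\le CE_K^N$. Together with \eqref{dominated} and Theorem \ref{small} this yields
\begin{equation}\label{uniform}
\sup_{K\le N<\infty}\E\big|Y_N^N-Y_K^N\big|\le C\sup_N\E\Big[e^{CE_0^N}\big(e^{CE^N_K}-1\big)\Big]\longrightarrow0\qquad(K\to\infty).
\end{equation}

\medskip
\emph{Step 3: The limit $N\to\infty$ for fixed $K$.} Put $X_\infty=\exp(\beta\int\log\rho\,d\nu_\infty\cc)$. We claim that
\begin{equation}\label{fixedK}
\E\big[U(\Theta_\rho\nu_N)\,X_N\,Y_K^N\big]\longrightarrow\E\big[U(\Theta_\rho\nu_\infty)\,X_\infty\,Y_K^\infty\big].
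\end{equation}
Write $\nu_N=\sum_{i\le K}\lambda_i\delta_{z_i}+r\tilde\nu_N$ with a probability measure $\tilde\nu_N$. The vector $(\lambda_1,\ldots,\lambda_K)$ is independent of the points and of $\tilde\nu_N$. By Scheff\'e's lemma its law converges in total variation to the one for $N=\infty$. The integrands in \eqref{fixedK} are bounded by a constant depending on $K$, by Proposition \ref{tree}. So we may use the limiting law of this vector for all $N$.

Now fix $r$, the points, and the sequence $\tilde\nu_N$. Almost surely $\tilde\nu_N\to\tilde\nu_\infty$ and $\frac1N\sum_{i\le N}\delta_{z_i}\to m$. For each $\lambda$ in the remaining simplex we then have $\nu_N\to\nu_\infty$. So the normalized potentials converge uniformly and $U(\Theta_\rho\nu_N)\to U(\Theta_\rho\nu_\infty)$. Denote the cells of $\nu_N$ by $A^N$. Uniform convergence implies that every limit point of points of $A^N(y_N)$ with $y_N\to y$ belongs to $A^\infty(y)$. This has two consequences.

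Firstly, $A^\infty(y)=\{g(y)\}$ for $m$-a.e.\ $y$, where $g$ is the map attached to $\nu_\infty$. By the extended continuous mapping theorem, both $\frac1N\sum_i\max_{A^N(z_i)}\log\rho$ and $\frac1N\sum_i\min_{A^N(z_i)}\log\rho$ converge to $\int\log\rho(g)\,dm$. Hence $X_N\to X_\infty$.

Secondly, for $i\le K$ the sets $A^N(z_i)$ and $A^\infty(z_i)$ have the same volume $\lambda_i$, so their indicator functions converge in $L^1$. Thus the maps $\lambda\mapsto(\lambda_i^\rho)_{i\le K}$ converge pointwise. They are locally equi-Lipschitz by Lemma \ref{chart}(iv). By the weak continuity of Jacobians \cite[Theorem 8.20]{Da}, for each choice of the root their bounded determinants converge weakly$^*$ in $L^\infty$ of the simplex.

All the other factors, including the indicator of the set where a given atom is the heaviest one, are bounded and converge pointwise. So the integrals over the simplex converge, and \eqref{fixedK} follows by dominated convergence.

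\medskip
\emph{Step 4: Conclusion.} In \eqref{finite} let first $N\to\infty$ and then $K\to\infty$, using \eqref{uniform}, \eqref{fixedK} and Step 1. We obtain
\begin{equation}\label{transform}
\int U\big(\Theta_\rho(\mu\cc)\big)\,e^{\beta\int\log\rho\,d\mu}\,Y_\rho^0(\mu)\,d\PP^\beta(\mu)=\int U\,d\Q^\beta
\end{equation}
for all continuous $U$, hence for all bounded Borel $U$. Since $\mu\mapsto\Theta_\rho(\mu\cc)$ is a homeomorphism and the density is positive, this is the assertion.
\end{proof}

\begin{corollary}\label{diffeo}
For every $C^{1,\alpha}$-diffeomorphism $h$ of $M$, $\alpha>0$, the map $\mu\mapsto h\star\mu$ is a homeomorphism of $\cP$ under which $\PP^\beta$ is quasi-invariant. Formula \eqref{main} holds for all bounded Borel functions $U$, with $Y_h^0$ given by \eqref{Yh}.
\end{corollary}

\begin{proof}
For $\rho=|\det Dh|$ we have $(h^{-1})_*m=\rho m$. Hence $h\star\mu=\Conj(\Theta_\rho(\mu\cc))$ and $\lambda_i^\rho=m(h(A_i))$. Apply \eqref{transform} to $U\circ\Conj$.
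\end{proof}

If $M=[0,1]$ and $h$ is increasing, then $f\circ h^{-1}$ is monotone with generalized inverse $h\circ g$. So $h\star\mu=h_*\mu$, and we recover the quasi-invariance theorem of \cite{RS}. As in dimension 1, differentiation yields an integration by parts formula.

\begin{corollary}
Let $u$ be H\"older continuous with $\int u\,dm=0$, and put $\lambda_i^u=\int_{A_i}u\,dm$. For $F(\mu)=\Phi(\int V_1\,d\mu\cc,\ldots,\int V_k\,d\mu\cc)$ with $\Phi\in C^1(\R^k)$ and $V_l\in C(M)$, put $D_uF=\sum_l\partial_l\Phi\cdot\int(V_l\circ f)\,u\,dm$. Then
$$\int D_uF\,d\PP^\beta=-\int F\cdot\Big[\beta\int_Mu\,d\mu-\frac{\lambda_1^u}{\lambda_1}+\sum_{i\ge2}\Big(\frac{\partial\lambda_i^u}{\partial\lambda_i}-\frac{\lambda_i^u}{\lambda_i}\Big)\Big]\,d\PP^\beta .$$
The series converges absolutely, and the bracket has moments of all orders.
\end{corollary}

\begin{proof}
Differentiate \eqref{transform} for $\rho=1+\varepsilon u$ at $\varepsilon=0$. The derivative of $\log Y_{\{1,\ldots,K\}}$ is the corresponding partial sum. By Proposition \ref{tree}, the $i$-th term is at most $\osc_{A_i}u$ in absolute value, and
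$$|\log Y_\rho^0-\log Y_{\{1,\ldots,K\}}|\le C|\varepsilon|\sum_{i>K}(\diam A_i)^\alpha .$$
So the derivative commutes with the limit in $K$. Theorem \ref{small} justifies differentiation under the integral.
\end{proof}

\section{Non-Degeneracy of the Wasserstein Diffusion}

Now let $M$ be a closed manifold. A cylinder function is a $C^1$-function of finitely many integrals $\int V\,d\mu$ with $V\in C^1(M)$. Following \cite{St24}, put
$$\cE_W(F)=\liminf_{\tilde F\to F\text{ in }L^2(\PP^\beta)}\ \frac12\int\|\nabla_W\tilde F\|^2\,d\PP^\beta ,$$
where $\tilde F$ runs through the cylinder functions and $\nabla_W$ is the Otto gradient. This is a regular, strongly local Dirichlet form, and the associated process is the Wasserstein diffusion. It is non-degenerate if and only if $\cE_W$ does not vanish identically on its domain \cite{St24}.

We fix a point $x_*$ such that either all sectional curvatures at $x_*$ are positive, or $M$ is flat near $x_*$. Write $B_r$ for the open ball of radius $r$ around $x_*$.

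\begin{theorem}\label{moves}
Let $\beta>0$. There is $\delta>0$ such that every $F\in C(\cP)$ with $\cE_W(F)=0$ satisfies
$$F\big(\exp(\nabla u)_*m\big)=F(m)$$
for all $u\in C_c^\infty(B_\delta)$ of sufficiently small $C^2$-norm. In particular,
$$\cE_W\Big(\mu\mapsto\int V\,d\mu\Big)>0$$
for every $V\in C^2(M)$ with $\Hess V(x_*)\neq0$.
\end{theorem}

The idea is to shrink one hole near $x_*$, and to show that $\mu$ then moves along a curve of finite Wasserstein energy. For $y,y'\in M$ and $p\in T_yM$ put
$$H_{y,y'}(p)=c(\exp_yp,y)-c(\exp_yp,y').$$
For any function $u$ on $M$ put
$$K_u(y)=\big\{p\in T_yM:\ |p|\le\delta,\ \ H_{y,y'}(p)\le u(y')-u(y)\text{ for all }y'\in M\big\}.$$
If $\psi$ is a potential with $\osc\psi<\delta^2/2$, then $x\in A(y)$ implies $c(x,y)\le\psi(x)-\psi(y)$, and hence $d(x,y)<\delta$. So in this case $A(y)=\exp_yK_\psi(y)$.

The next lemma rests on the computation of Kim and McCann \cite{KM} behind Loeper's maximum principle \cite{Lo}. It is a local, exponential version of the convexity theorem for potentials in \cite{FKM}.

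\begin{lemma}\label{mean}
There are $\kappa,\delta>0$, with $10\delta$ less than the injectivity radius, such that the following holds for all $y\in B_{5\delta}$.
\begin{enumerate}
\item The Jacobian of $\exp_y$ is log-concave on $\{|p|\le\delta\}$.
\item Let $u_0,u_1$ be functions of oscillation at most $\delta^2$. Define $\bar u$ by $e^{\kappa\bar u}=\frac12(e^{\kappa u_0}+e^{\kappa u_1})$, and put $\theta=\frac12e^{\kappa(u_1-\bar u)(y)}$. Then
$$(1-\theta)K_{u_0}(y)+\theta K_{u_1}(y)\subset K_{\bar u}(y).$$
In particular, $K_{u_0}(y)$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The logarithm of the Jacobian has Hessian $-\frac13\mathrm{Ric}_y$ at $p=0$. This is negative definite near $x_*$ in the first case. In the flat case the Jacobian is constant.

(ii) For $x$ near $x_*$ and small $q\in T_xM$ consider the Ma-Trudinger-Wang tensor \cite{MTW}
$$\mathfrak S_{x,q}(\xi,\eta)=-\partial_s^2\partial_t^2\big|_{s=t=0}\ c\big(x_t,\exp_x(q+s\eta)\big),$$
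where $x_t$ is a curve with $x_0=x$ and $\dot x_0=\xi$. It does not depend on the acceleration of the curve, because $\nabla_xc(x,\exp_x(q+s\eta))=-q-s\eta$ is affine in $s$. On orthonormal pairs, $\mathfrak S_{x,0}$ is $\frac23$ times the sectional curvature \cite{Lo}. In the flat case it vanishes. By homogeneity and compactness, in both cases there is $\kappa>0$ with
$$\mathfrak S_{x,q}(\xi,\eta)\ge-2\kappa\langle\xi,\eta\rangle^2$$
for all $(x,q)$ near $(x_*,0)$ and all $\xi,\eta$.

Let $\delta$ be small, $d(y,y')\le4\delta$ and $|p|\le\delta$. Put $x_t=\exp_y(p+tv)$ and $\xi=\dot x_0$. Join $y$ to $y'$ by $y_s=\exp_{x_0}(q+s\eta)$, $s\in[0,1]$, and put $k(s,t)=H_{y,y_s}(p+tv)$. Then $k(0,t)=0$, and $\partial_sk(0,t)=\langle p+tv,\dot y_0\rangle$ is affine in $t$. Moreover, $\partial_tk(s,0)=s\langle\xi,\eta\rangle$. Taylor's formula in $s$ gives
$$\partial_t^2k(1,0)=\int_0^1(1-s)\,\mathfrak S_{x_0,q+s\eta}(\xi,\eta)\,ds\ge-\kappa\,\big(\partial_tk(1,0)\big)^2 .$$
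Thus $e^{\kappa H_{y,y'}}$ is convex on $\{|p|\le\delta\}$. For $p_i\in K_{u_i}(y)$ and $p=(1-\theta)p_0+\theta p_1$ we get
$$e^{\kappa H_{y,y'}(p)}\le(1-\theta)e^{\kappa(u_0(y')-u_0(y))}+\theta e^{\kappa(u_1(y')-u_1(y))}=e^{\kappa(\bar u(y')-\bar u(y))}.$$
If $d(y,y')>4\delta$, then simply $H_{y,y'}(p)\le-4\delta^2\le\bar u(y')-\bar u(y)$. Hence $p\in K_{\bar u}(y)$. Taking $u_1=u_0$ shows that the closed set $K_{u_0}(y)$ is midpoint convex.
\end{proof}

\begin{proposition}\label{curve}
Let $\nu$ and $I$ be as in Section 4, with $\osc\psi<\delta^2/4$ and $\sum_{i\notin I}\diam A_i<\delta$. Let $j\in I$ with $z_j\in B_\delta$. Suppose that $\nu_t\in\Delta_I$, $t\in[0,\tau]$, have potentials with
$$\psi_t(z_i)=\psi(z_i)\quad(i\in I\setminus\{j\}),\qquad e^{\kappa\psi_t(z_j)}=e^{\kappa\psi(z_j)}+t,$$
and that $\psi_\tau(z_j)-\psi(z_j)<\delta^2/4$. Then $t\mapsto\mu_t=\nu_t\cc$ is locally absolutely continuous on $]0,\tau[$ with respect to $W_2$, with locally square integrable speed.
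\end{proposition}

\begin{proof}
By Lemma \ref{chart}(i), $\psi_t$ increases with $t$ and is uniformly Lipschitz in $t$, and $\psi\le\psi_t<\psi+\delta^2/4$. So all these potentials have oscillation less than $\delta^2/2$.

\medskip
\emph{Step 1: $\psi_\tau=\psi$ outside $B_{4\delta}$.} Put $\psi'=\psi_\tau$ and $w=\psi'-\psi\ge0$. Note that $A_j\subset B_{2\delta}$. The cells cover almost all of $M$, and those with $i\notin I$ have total diameter less than $\delta$. So there is $r\in\,]2\delta,3\delta[$ such that each $A_i$, $i\notin I$, lies either in $B_r$ or in $\Omega=M\setminus\overline{B_r}$, and such that the cells cover almost all of the sphere $\partial B_r$. This sphere is then covered by the finitely many closed sets $A_i$, $i\in I\setminus\{j\}$. On these sets $\varphi'\ge\varphi$, and $\varphi'\le\varphi$ everywhere. Hence $\varphi'=\varphi$ on $\partial B_r$.

We claim that $A_i\subset\Omega$ implies $A_i'\subset\Omega$ for $i\notin I$. This is clear if $z_i\notin B_{5\delta}$. Otherwise let $u=\psi'$ except for $u(z_i)=\psi(z_i)$. The set $\exp_{z_i}K_u(z_i)$ is connected by Lemma \ref{mean}, and it contains $A_i\cup A_i'$. Each of its points satisfies $\varphi'(x)\le-c(x,z_i)-\psi(z_i)$. Such a point on $\partial B_r$ would belong to $A_i$, which is impossible. This proves the claim.

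Since $m(A_i')=m(A_i)$ for $i\notin I$, and $w(z_i)=0$ for $i\in I\setminus\{j\}$, we conclude that
$$\int_\Omega w\circ f'\,dm\ge\sum_{i\notin I,\ A_i\subset\Omega}w(z_i)\lambda_i=\int_\Omega w\circ f\,dm .$$
By \eqref{basic}, $\nabla\varphi=\nabla\varphi'$ a.e.\ on $\Omega$. So $\varphi=\varphi'$ outside $B_r$. If $w(y)>0$, then $\varphi>\varphi'$ on $A'(y)$. Hence $A'(y)\subset B_r$ and $y\in B_{4\delta}$.

\medskip
\emph{Step 2: $\Psi_t=e^{\kappa\psi_t}$ is concave in $t$.} Let $\bar u$ be the mean of $\psi_{t-h}$ and $\psi_{t+h}$ as in Lemma \ref{mean}, and put $W=\{\bar u>\psi_t\}$. This set lies in $B_{4\delta}$ and contains no $z_i$ with $i\in I$. Consider the potential $\bar\psi=(\bar u\cc)\cc\le\bar u$. For $y\in W$ the set $K_{\bar u}(y)$ is nonempty by Lemma \ref{mean}. Therefore $\bar\psi(y)=\bar u(y)$, and the cell of $y$ for $\bar\psi$ contains $\exp_yK_{\bar u}(y)$. In particular, $W=\{\bar\psi>\psi_t\}$.

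If $z_i\in W$, then the cells of $z_i$ at the times $t\pm h$ both have volume $\lambda_i$. By Lemma \ref{mean} and the Pr\'ekopa-Leindler inequality, its cell for $\bar\psi$ has volume at least $\lambda_i$. Hence $\bar\nu\ge\nu_t$ on $W$, and $W$ is empty by Lemma \ref{comparison}. That is,
$$R:=2\Psi_t-\Psi_{t+h}-\Psi_{t-h}\ge0 .$$

\medskip
\emph{Step 3: The energy estimate.} By semiconvexity, $\Delta\Psi_t\ge-C$ in the sense of distributions. Consider the continuous function $\Xi(t)=\int(\frac12|\nabla\Psi_t|^2-C\Psi_t)\,dm$. Expanding the squares, we find
\begin{align*}
\Xi(t+h)+\Xi(t-h)-2\Xi(t)&=\frac12\sum_\pm\|\nabla(\Psi_{t\pm h}-\Psi_t)\|_{L^2}^2+\int R\,(\Delta\Psi_t+C)\,dm\\
&\ge\frac12\|\nabla(\Psi_{t+h}-\Psi_t)\|_{L^2}^2 .
\end{align*}
Thus $\Xi$ is convex. So the integral of the left hand side over a compact subinterval of $]0,\tau[$ is $O(h^2)$. By the difference quotient criterion, $t\mapsto\Psi_t$ belongs to $H^1_{loc}(]0,\tau[;H^1(M))$. Finally,
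$$W_2(\mu_s,\mu_t)\le C\|\nabla\psi_s-\nabla\psi_t\|_{L^2}\le C\|\Psi_s-\Psi_t\|_{H^1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{moves}]
Let $\cE_W(F)=0$. Choose cylinder functions $F_l$ such that
$$G=\sum_l\big(|F_l-F|+\|\nabla_WF_l\|\big)\in L^2(\PP^\beta).$$

\emph{Step 1: $F$ is constant along almost every curve of Proposition \ref{curve}.} Use the labelling of Section 3 for $\nu_\infty$, and fix $I=\{1,\ldots,N\}$ and $j\in I$. The conditional law on $\Delta_I$ has a positive continuous density, and the heights are locally bi-Lipschitz coordinates. By Fubini's theorem, for a.e.\ $\nu_\infty$ the function $G^2$ is locally integrable along the $a_j$-coordinate line through $\nu_\infty$. Suppose that Proposition \ref{curve} applies to a segment of this line. Then for a.e.\ $s<t$ in $]0,\tau[$,
$$|F(\mu_t)-F(\mu_s)|=\lim_l|F_l(\mu_t)-F_l(\mu_s)|\le\lim_l\int_s^t\|\nabla_WF_l\|(\mu_r)\,|\dot\mu_r|\,dr=0 .$$
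By continuity, $F$ is constant on the segment.

\medskip
\emph{Step 2: Finitely many atoms.} Fix distinct points $\bar z_1,\ldots,\bar z_N$, $N\ge2$. For $a\in\R^N$ put $\varphi_a=\max_i[-c(\cdot,\bar z_i)-a_i]$. Let $\nu_a=\exp(\nabla\varphi_a)_*m$, a measure on these $N$ points. Let $\mathcal H$ be the open set of all $a$ such that $\osc\varphi_a<\delta^2/4$ and $\nu_a$ charges every $\bar z_i$. We claim that if $\bar z_j\in B_\delta$, then $F(\nu_a\cc)$ is locally independent of $a_j$ on $\mathcal H$.

Fix $a\in\mathcal H$. With positive probability, the first $N$ atoms and weights of $\nu_\infty$ are as close as we like to those of $\nu_a$. Then $r^\infty_{N+1}$ is small, and by \eqref{conditional} so is the conditional expectation of $\sum_{i>N}\diam A_i$. Hence there are $\nu^k\to\nu_a$ to which Step 1 applies and which satisfy the assumptions of Proposition \ref{curve}. Their curves exist on a common interval $[0,\tau]$. Indeed, the heights have open image, and by Lemma \ref{chart}(ii) the weights move at a bounded rate, so they stay positive.

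As $k\to\infty$, every limit point of $\nu_t^k$ is carried by the $\bar z_i$ and has heights $a+se_j$, where $e^{\kappa(a_j+s)}=e^{\kappa a_j}+t$. So it equals $\nu_{a+se_j}$. Thus $F(\nu_{a+se_j}\cc)=F(\nu_a\cc)$ for all small $s>0$. This holds at every $a\in\mathcal H$ and $F$ is continuous, so the claim follows.

\medskip
\emph{Step 3: Smooth potentials.} Let $u\in C_c^\infty(B_\delta)$ have small $C^2$-norm, and let $s\in[0,1]$. For $x=\exp_y(s\nabla u(y))$, the function $su+c(x,\cdot)$ is strictly convex near $x$ and large away from $x$. So it has its unique minimum at $y$. Hence $su$ is a potential, and $a(s)=(su(\bar z_i))_i$ belongs to $\mathcal H$ as soon as the $\bar z_i$ form a fine enough net. Along this path only coordinates with $\bar z_i\in B_\delta$ change. By Step 2, $F(\nu_{a(1)}\cc)=F(\nu_{a(0)}\cc)$. As the net is refined, $\varphi_{a(s)}\to(su)\cc$ uniformly. We obtain $F(\exp(\nabla u)_*m)=F(m)$.

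For $F(\mu)=\int V\,d\mu$, replace $u$ by $su$ and differentiate twice at $s=0$. This gives $\int\Hess V(\nabla u,\nabla u)\,dm=0$ for all $u\in C_c^\infty(B_\delta)$. Take $u=k^{-1}\chi\cos(k\phi)$ with $\chi\in C_c^\infty(B_\delta)$ and $\phi$ linear in normal coordinates, and let $k\to\infty$. It follows that $\Hess V=0$ on $B_\delta$.
\end{proof}

\begin{corollary}
For every $\beta>0$ the Wasserstein diffusion is non-degenerate
\begin{enumerate}
\item on every closed manifold of positive sectional curvature, where moreover $\cE_W(\mu\mapsto\int V\,d\mu)>0$ for every non-constant $V\in C^2(M)$;
\item on every closed hypersurface of $\R^{n+1}$;
\item on every closed surface of nonnegative Euler characteristic;
\item for a $C^1$-dense set of metrics on any closed manifold.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) On a closed manifold, a function with vanishing Hessian is constant. (ii) Curves are flat. For $n\ge2$, a point farthest from the origin has positive sectional curvature. (iii) By the Gauss-Bonnet theorem the surface is flat or has a point of positive curvature. (iv) In normal coordinates, a metric can be made flat on a small ball by a $C^1$-small change.
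\end{proof}

\begin{remark}
Curvature enters only through Lemma \ref{mean}. Its convexity statement fails near points with a plane of negative curvature \cite{Lo}. We do not know whether the Wasserstein diffusion is non-degenerate on closed hyperbolic manifolds. The results of Sections 2 to 5 hold there without restriction.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BK} M. Bansil, J. Kitagawa, \emph{Quantitative stability in the geometry of semi-discrete optimal transport}. arXiv:2002.02022.

\bibitem{Da} B. Dacorogna, \emph{Direct Methods in the Calculus of Variations}, 2nd ed. Springer, 2008.

\bibitem{FKM} A. Figalli, Y.-H. Kim, R. J. McCann, \emph{When is multidimensional screening a convex program?} J. Econom. Theory 146 (2011), 454--478.

\bibitem{KM} Y.-H. Kim, R. J. McCann, \emph{Continuity, curvature, and the general covariance of optimal transportation}. J. Eur. Math. Soc. 12 (2010), 1009--1040.

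\bibitem{KLM} J. Kitagawa, C. Letrouit, Q. M\'erigot, \emph{Stability of optimal transport maps on Riemannian manifolds}. arXiv:2504.05412.

\bibitem{KMT} J. Kitagawa, Q. M\'erigot, B. Thibert, \emph{Convergence of a Newton algorithm for semi-discrete optimal transport}. J. Eur. Math. Soc. 21 (2019), 2603--2651.

\bibitem{Lo} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems}. Acta Math. 202 (2009), 241--283.

\bibitem{MTW} X.-N. Ma, N. S. Trudinger, X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}. Arch. Ration. Mech. Anal. 177 (2005), 151--183.

\bibitem{Mc} R. J. McCann, \emph{Polar factorization of maps on Riemannian manifolds}. Geom. Funct. Anal. 11 (2001), 589--608.

\bibitem{MDC} Q. M\'erigot, A. Delalande, F. Chazal, \emph{Quantitative stability of optimal transport maps and linearization of the 2-Wasserstein space}. arXiv:1910.05954.

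\bibitem{Pi} J. Pitman, \emph{Combinatorial Stochastic Processes}. Lecture Notes in Math. 1875, Springer, 2006.

\bibitem{RS} M.-K. von Renesse, K.-T. Sturm, \emph{Entropic measure and Wasserstein diffusion}. Ann. Probab. 37 (2009), 1114--1191.

\bibitem{RYZ} M.-K. von Renesse, M. Yor, L. Zambotti, \emph{Quasi-invariance properties of a class of subordinators}. Stochastic Process. Appl. 118 (2008), 2038--2057.

\bibitem{St09} K.-T. Sturm, \emph{Entropic measure on multidimensional spaces}. arXiv:0901.1815.

\bibitem{St24} K.-T. Sturm, \emph{Wasserstein diffusion on multidimensional spaces}. arXiv:2401.12721.

\bibitem{Tu} W. T. Tutte, \emph{The dissection of equilateral triangles into equilateral triangles}. Proc. Cambridge Philos. Soc. 44 (1948), 463--482.

\bibitem{Vi} C. Villani, \emph{Optimal Transport, Old and New}. Springer, 2009.

\end{thebibliography}

\end{document}
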